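\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Capa}{\operatorname{Cap}}

\title{Capacity and hitting probabilities\\ for non-linear systems of stochastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} Let $u$ solve a system of $d$ non-linear stochastic wave equations in spatial dimension $k\in\{1,2,3\}$, with smooth coefficients and a uniformly elliptic diffusion matrix. The noise is white in time and has a Riesz covariance of exponent $\beta$ in space. We prove that the probability that $u$ hits a Borel set is bounded both above and below by constant multiples of the Bessel-Riesz capacity of that set, with index $d-\frac{2(k+1)}{2-\beta}$. Hence the polar sets are exactly the sets of capacity zero, and points are polar if and only if $d(2-\beta)\ge 2(k+1)$. The corresponding statement holds on every affine subspace of space-time. The upper bound appears to be new even for linear systems, and its proof uses no Markov property.

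\medskip
\noindent{\bf Keywords:} Hitting probabilities, stochastic wave equation, capacity, polar sets, critical dimension, Malliavin calculus.

\smallskip
\noindent{\sl Mathematics Subject Classification.} Primary: 60H15, 60J45; Secondary: 60H07, 60G60.

\section{Introduction}

This paper concerns the sets visited by the $\R^d$-valued solution of the system
\begin{equation}\label{spde}
\Big(\frac{\partial^2}{\partial t^2}-\Delta\Big)u=\sigma(u)\dot M+b(u),\qquad u(0,\cdot)=\frac{\partial u}{\partial t}(0,\cdot)=0,
\end{equation}
on $\R_+\times\R^k$, where $k\in\{1,2,3\}$, $\sigma:\R^d\to\R^{d\times d}$ and $b:\R^d\to\R^d$. The $d$ components of the noise are independent, centered and Gaussian, with covariance
\[
E[M^j(\varphi)M^j(\psi)]=\int_0^\infty ds\iint \frac{\varphi(s,y)\psi(s,y')}{|y-y'|^{\beta}}\,dy\,dy',\qquad 0<\beta<2\wedge k.
\]
Let $G$ be the fundamental solution of the wave equation. For $q=(t,x)$, write $G_q(s,\cdot)=G(t-s,x-\cdot)$, with $G(t)=0$ for $t\le0$. As in \cite{D99}, the meaning of \eqref{spde} is
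\begin{equation}\label{mild}
u(q)=\iint G_q\,\sigma(u)\,dM+\iint b(u(s,y))\,G_q(s,dy)\,ds.
\end{equation}
Throughout, we make the two assumptions of \cite{DSS15}.
\begin{description}
\item[(P1)] The functions $\sigma$ and $b$ are $C^\infty$, their derivatives of every positive order are bounded, and $\sigma$ is bounded.
\item[(P2)] There is $c>0$ such that $|\sigma(z)^{\sf T}\theta|\ge c|\theta|$ for all $z,\theta\in\R^d$.
\end{description}
We set
\[
H=\frac{2-\beta}{2}\in\,]0,1[,\qquad Q_*=\frac{k+1}{H}=\frac{2(k+1)}{2-\beta}.
\]

Let $\Theta\subset\,]0,\infty[\,\times\R^k$ be a compact box and let $A$ range over the Borel subsets of a bounded set. For constant $\sigma$ and $b=0$, Dalang and Sanz-Sol\'e \cite{DSS10} showed that
\begin{equation}\label{gauss}
c\Capa_{d-Q_*}(A)\le P\{u(\Theta)\cap A\ne\emptyset\}\le C\,\cH_{d-Q_*}(A),
\end{equation}
where $\Capa$ is Bessel-Riesz capacity and $\cH_{d-Q_*}$ is Hausdorff measure. Under (P1) and (P2), they proved in \cite{DSS15} that for each $\delta>0$,
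\begin{equation}\label{old}
c\Capa_{d-Q_*+\frac{4d^2}{2-\beta}+\delta}(A)\le P\{u(\Theta)\cap A\ne\emptyset\}\le C\,\cH_{d-Q_*-\delta}(A).
\end{equation}
They left open the optimal index in the lower bound, and the polarity of points in a range of dimensions. For $k=3$ and $\beta=1$, for example, \eqref{old} does not decide whether points are polar when $2\le d\le8$.

Even \eqref{gauss} does not identify the polar sets, nor does it treat points when $d=Q_*$. Points in the critical dimension were handled by Dalang, Mueller and Xiao \cite{DMX17} for a class of Gaussian fields that includes linear systems of wave equations. For non-linear heat equations, the bounds of \cite{DKN09} were brought to the form \eqref{gauss} in \cite{DP} (lower bound) and \cite{DNP} (upper bound, for independent components); the critical dimension is studied in \cite{DMX21} and in the preprint \cite{LX23}. Upper bounds by \emph{capacity} are known for the Brownian sheet \cite{KS}, and for hyperbolic systems in one space dimension with white noise \cite{DN04}. Both rely on multiparameter martingales. For other Gaussian fields, the characterization of polar sets is described as unresolved in \cite{HLX}.

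Our main result gives matching bounds under the hypotheses of \eqref{old}.

\begin{thm}\label{main}
Assume (P1) and (P2). Let $\Pi$ be an affine subspace of $\R^{1+k}$ of dimension $N\ge1$, and let $\Theta\subset\Pi\cap\{t>0\}$ be compact with positive $N$-dimensional Lebesgue measure. For every compact $\mathcal O\subset\R^d$, there is $C<\infty$ such that for all Borel sets $A\subset\mathcal O$,
\[
C^{-1}\Capa_{d-\frac{2N}{2-\beta}}(A)\le P\{u(\Theta)\cap A\ne\emptyset\}\le C\Capa_{d-\frac{2N}{2-\beta}}(A).
\]
\end{thm}

The three cases considered in \cite{DSS15} are space-time boxes ($N=k+1$), a fixed position ($N=1$) and a fixed time ($N=k$). Call $A$ \emph{polar} if, almost surely, $u(t,x)\notin A$ for all $t>0$ and $x\in\R^k$. Standard properties of capacity (see \cite[Chapter 8]{Mat}) give the following.

\begin{cor}
Assume (P1) and (P2).

(a) A Borel set $A$ is polar if and only if $\Capa_{d-Q_*}(A)=0$.

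(b) Points are polar if $d\ge Q_*$, and non-polar if $d<Q_*$.

(c) If $d\ge Q_*$, every Borel set of $\sigma$-finite $\cH_{d-Q_*}$ measure is polar. In particular, \eqref{gauss} holds for the non-linear system.
\end{cor}

Section \ref{s-lower} proves the lower bound by the second moment method, with joint densities estimated by Malliavin calculus as in \cite{DKN09,DSS15}. The loss in \eqref{old} is removed in two steps. We estimate increments with the exact exponent $H$, rather than with the exponents below $H$ of \cite{DSS09,HHN}. We then localize the Malliavin matrix on time windows that may be much longer than the distance between the points. This also works for more than two points, which is needed later.

Section \ref{s-cond} reduces the upper bound to a law of large numbers over scales. From the equilibrium measure of $A$ we build occupation integrals $Z_m$, whose means are at most a constant times the capacity. A visit to $A$ makes $Z_m$ exceed a small threshold for all large $m$. We show that, outside events of summable probability, this property passes from $m+1$ to $m$. The argument borrows the dyadic form of energy from \cite{BP,PP}. It is modelled on the link between capacity and percolation on trees \cite{Ly}, and on size-biasing along a spine \cite{LPP}.

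Section \ref{s-upper} verifies the law of large numbers. Increments of a stochastic wave depend on $\sigma(u)$ along the whole backward light cone (compare \cite{HK}), so they are only conditionally Gaussian at small scales. We condition on the low frequencies of the noise. Section \ref{s-app} contains three auxiliary estimates.

\medskip
We now fix notation. The Bessel-Riesz kernel $\mathcal K_\alpha(r)$ equals $r^{-\alpha}$ if $\alpha>0$, $\log(e+1/r)$ if $\alpha=0$, and $1$ if $\alpha<0$. We put
\[
I_\alpha(\mu)=\iint\mathcal K_\alpha(|z-z'|)\,\mu(dz)\mu(dz'),\qquad \Capa_\alpha(A)=\big[\inf I_\alpha(\mu)\big]^{-1},
\]
the infimum being over probability measures on $A$. From now on $\Pi,\Theta,\mathcal O$ are fixed, $dq$ is Lebesgue measure on $\Pi$, and
\[
Q=N/H,\qquad \alpha=d-Q.
\]
Let $\cD_j$ be the family of half-open dyadic cubes of side $2^{-j}$ in $\R^d$. For a finite measure $\mu$, of total mass $\|\mu\|$, and for $i\ge0$, set
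\[
\cE_i(\mu)=\sum_{j\ge i}2^{j\alpha}\sum_{B\in\cD_j}\mu(B)^2.
\]
Non-negative functions are identified with measures. Let $\Theta_m$ be the closed $2^{-m}$-neighbourhood of $\Theta$ in $\Pi$. We fix $m_*$ and a compact set $\T\subset[t_*,T]\times\R^k$, with $t_*>0$, that contains $\Theta_{m_*-1}$.

Let $\cH$ be the Hilbert space with norm
\[
\|\varphi\|_\cH^2=\iint\frac{\varphi(dy)\varphi(dy')}{|y-y'|^\beta}=c\int|\hat\varphi(\xi)|^2|\xi|^{\beta-k}d\xi,
\]
and let $\cH_T=L^2([0,T];\cH)$. The measure $G(1)$ is a symmetric probability on the closed unit ball, and $G(t)$ is the image of $tG(1)$ under $y\mapsto ty$. Moreover $\hat G(t,\xi)=\sin(t|\xi|)/|\xi|$, so that $\|G(t)\|_\cH=ct^H$ and
\begin{equation}\label{Ghat}
|\hat G_q(s,\xi)-\hat G_{q'}(s,\xi)|\le2\min(|q-q'|,|\xi|^{-1}).
\end{equation}
For $q\ne q'$ we use the normalized increments
\[
X_{q,q'}=\frac{u(q)-u(q')}{|q-q'|^H},\qquad K_{q,q'}=\frac{G_q-G_{q'}}{|q-q'|^H}.
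\]

We write $\|\cdot\|_p$ for $L^p(\Omega)$ norms, also of Hilbert-valued variables, and $\|\cdot\|_{m,p}$ for the Malliavin-Sobolev norms. For a random field $Z$ on $\R^k$ with values in a separable Hilbert space $\mathbb E$, and for $r>0$, set
\[
[Z]_{r,p}=\sup_{y,y'}\frac{\|Z(y)-Z(y')\|_p}{(r+|y-y'|)^H}.
\]
For a signed measure $\nu$ and $p\ge2$, Minkowski's inequality gives
\begin{equation}\label{pos}
\big\|\,\|Z\nu\|_{\cH\otimes\mathbb E}\big\|_p\le\big\|\,|\nu|\,\big\|_\cH\,\sup_y\|Z(y)\|_p.
\end{equation}
We fix a radial Schwartz function $\phi$ on $\R^k$ with $0\le\hat\phi\le1$, such that $\hat\phi=1$ on $\{|\xi|\le1\}$ and $\hat\phi=0$ on $\{|\xi|\ge2\}$. We put $\phi_\lambda=\lambda^k\phi(\lambda\,\cdot)$. The positive constants $c,C,\kappa$ may change from line to line.

Two known facts about \eqref{mild} will be used. Both hold under (P1) and (P2), and both are also used in \cite{DSS15}.
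\begin{description}
\item[(F1)] (\cite{D99}, \cite[Theorem 7.1]{SS}; for systems, see \cite[Section 2.2]{DSS15}.) There is a unique solution, obtained by Picard iteration. It satisfies $\sup_{q\in[0,T]\times\R^k}\|u(q)\|_{m,p}<\infty$ for all $m$ and $p$. Its Malliavin derivatives solve the equations obtained by differentiating \eqref{mild}.
\item[(F2)] (\cite{EN}.) For $t>0$, the continuous density $\pi_q$ of $u(q)$ is strictly positive on $\R^d$.
\end{description}

\section{Lower bounds on hitting probabilities}\label{s-lower}

The aim of this section is the first half of Theorem \ref{main}.

\begin{thm}\label{lower}
There is $c>0$ such that $P\{u(\Theta)\cap A\ne\emptyset\}\ge c\Capa_\alpha(A)$ for every Borel set $A\subset\mathcal O$.
\end{thm}

The proof is given in Section \ref{ss-lower}, after the necessary density estimates.

\subsection{Moments of increments}

\begin{prop}\label{incr}
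For all $m\ge0$ and $p\ge2$, and all $q,q'\in[0,T]\times\R^k$,
\[
\|u(q)-u(q')\|_{m,p}\le C|q-q'|^H.
\]
In particular $u$ has a continuous version, with which we work.
\end{prop}

\begin{proof}
Let $0<r\le1$ and $|q-q'|\le1$. The $m$-th derivative of a stochastic integral is the stochastic integral of the $m$-th derivative of the integrand, plus $m$ terms equal to the $(m-1)$-th derivative of the integrand with permuted variables. We apply the inequalities of Burkholder and Minkowski, and then Lemma \ref{product} with $\ep=T+2$ and with $r+|q-q'|$ in place of $r$. Using (F1), we get
\begin{multline}\label{Dm}
\|D^m(u(q)-u(q'))\|_p^2\le C(r+|q-q'|)^{2H}\\
\times\Big(1+\sum_{j\le m}\int_0^{t\vee t'}\big([D^j\sigma(u(s))]_{r,p}^2+[D^jb(u(s))]_{r,p}^2\big)\,ds\Big).
\end{multline}
By (F1), this also holds when $|q-q'|>1$. For $g=\sigma$ or $g=b$, the chain rule, (P1) and (F1) give
\[
[D^jg(u(s))]_{r,p}\le C[D^ju(s)]_{r,p}+C\sum_{l<j}[D^lu(s)]_{r,2p}.
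\]
Suppose that, for all $l<m$ and all $p$, $[D^lu(s)]_{r,p}$ is bounded uniformly in $r$ and $s$. Taking $t=t'$ in \eqref{Dm} yields
\[
[D^mu(t)]_{r,p}^2\le C+C\int_0^t[D^mu(s)]_{r,p}^2\,ds.
\]
For fixed $r$, the left side is bounded in $t$ by (F1). Gronwall's lemma therefore gives a bound that does not depend on $r$. By induction this holds for every $m\ge0$. Insert these bounds in \eqref{Dm} and let $r\to0$.
\end{proof}

For an interval $J\subset[0,T]$, let $D^J$ be the Malliavin derivative restricted to the noise at times in $J$.

\begin{lem}\label{freeze}
Let $J$ have length at most $\ep\le1$. If $q,q'\in J\times\R^k$ and $0<|q-q'|\le\ep$, then for $p\ge2$,
\[
\big\|D^JX_{q,q'}-1_JK_{q,q'}\,\sigma(u(q))\big\|_p\le C\ep^{(1+H)/2}.
\]
\end{lem}

\begin{proof}
The field $U=D^Ju$ vanishes up to time $\inf J$. On $J\times\R^k$ it satisfies
\begin{equation}\label{U}
U(q)=1_JG_q\sigma(u)+\int_J\!\int G_q\,\sigma'(u)U\,dM+\int_J\!\int b'(u)U\,G_q(s,dy)\,ds.
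\end{equation}
By \eqref{pos} and Gronwall's lemma, $\|U(q)\|_p\le C\ep^{1/2}$ for every $p$. By Proposition \ref{incr},
\[
[\sigma'(u(s))U(s)]_{r,p}+[b'(u(s))U(s)]_{r,p}\le C[U(s)]_{r,p}+C\ep^{1/2}.
\]
Arguing as for \eqref{Dm}, we obtain $[U(t)]_{r,p}^2\le C\ep+C\int_{\inf J}^t[U(s)]_{r,p}^2ds$. Hence $[U(t)]_{r,p}\le C\ep^{1/2}$ for $t\in J$, uniformly in $r$. By Lemma \ref{product}, the last two terms of \eqref{U} thus contribute at most $C\ep$ to $\|D^JX_{q,q'}\|_p$.

For the first term, fix $s\in J$ and apply Lemma \ref{product}, with the present $\ep$, to $Z=\sigma(u(s,\cdot))-\sigma(u(q))$. Here $\|Z(x)\|_p\le C\ep^H$ and $[Z]_{r,p}\le C$. After integration over $J$, the resulting error is at most $C\ep^{1/2+H}$.
\end{proof}

\subsection{Study of the Malliavin matrix}

For $\omega\in S^{k-1}$, put $\tau_\omega(t,x)=t-x\cdot\omega$. We give $S^{k-1}$ its uniform probability measure.

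Let $q_0,\dots,q_m$ be distinct points with $t_0\le\dots\le t_m$, and let $\rho_a=|q_a-q_{a-1}|$. We call this sequence a \emph{$c_0$-chain} if, for each $a\ge1$, the set
\begin{equation}\label{chain}
\big\{\omega\in S^{k-1}:\ |\tau_\omega(q_j-q_l)|\ge c_0\rho_a\ \text{ for all } l<a\le j\big\}
\end{equation}
has measure at least $c_0$. A block of consecutive points of a $c_0$-chain is again a $c_0$-chain. Any two distinct points, ordered by time, form a $\frac14$-chain: use the directions with $(x_0-x_1)\cdot\omega\ge|x_1-x_0|/2$.

\begin{prop}\label{det}
Let $q_0,\dots,q_m$ be a $c_0$-chain in $\T$, and let $\gamma$ be the Malliavin matrix of $(u(q_0),\dots,u(q_m))$. For every $p$,
\[
\|(\det\gamma)^{-1}\|_p\le C\prod_{a=1}^m\rho_a^{-2Hd},
\]
where $C$ depends on the chain only through $m$ and $c_0$.
\end{prop}

\begin{proof}
Let $\ep>0$ be small. Cut the chain into blocks at each index $a$ with $t_a-t_{a-1}\ge\ep$. To a block $q_a,\dots,q_{a'}$ associate the interval $J=[t_a-\ep,t_{a'}]$, whose length is at most $(m+1)\ep$. Write $\gamma^J$ for Malliavin matrices computed with $D^J$.

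The Gram determinant of a family of vectors is that of an initial subfamily, multiplied by that of the remaining vectors projected orthogonally to the subfamily. Gram determinants decrease under further projection, and $D^Ju(q_j)=0$ for $j<a$. Therefore
\begin{equation}\label{blocks}
\det\gamma\ge\prod_{\rm blocks}\det\gamma^J(u(q_a),\dots,u(q_{a'})).
\end{equation}

Within a block, call $j$ \emph{short} if $j>a$ and $\rho_j\le\ep$. Put
\[
(\zeta_j,K_j)=\begin{cases}(X_{q_j,q_{j-1}},\,K_{q_j,q_{j-1}})&\text{if $j$ is short,}\\ (\ep^{-H}u(q_j),\,\ep^{-H}G_{q_j})&\text{otherwise.}\end{cases}
\]
Lemma \ref{freeze} gives
\[
\|D^J\zeta_j-1_JK_j\sigma(u(q_j))\|_p\le C\ep^{(1+H)/2}.
\]
(If $j$ is not short, apply that lemma to the points $q_j$ and $(\inf J,x_j)$.) So, for every $p$, outside an event of probability $C_p\ep^p$ all these differences have norm at most $\ep^{1/2+H/4}$. On the other hand, Lemma \ref{lnd}, applied to each of the $d$ components, and (P2) give
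\[
\Big\|1_J\sum_jK_j\,\sigma(u(q_j))^{\sf T}\theta_j\Big\|_{\cH_T^d}^2\ge c\,\ep\sum_j|\theta_j|^2\qquad\text{for all }\theta_j\in\R^d.
\]
Outside the exceptional event, the eigenvalues of $\gamma^J(\zeta_a,\dots,\zeta_{a'})$ are thus at least $c\ep$.

The passage from $(\zeta_j)$ to $(u(q_j))$ is triangular. It multiplies the determinant by $\rho_j^{2Hd}$ for each short $j$, and by $\ep^{2Hd}$ for each other $j$. Since the $\rho_j$ are bounded, \eqref{blocks} yields
\[
P\Big\{\det\gamma<c\,\ep^{C_1}\prod_{a=1}^m\rho_a^{2Hd}\Big\}\le C_p\ep^p
\]
for all small $\ep$ and all $p$, with $c$ and $C_1$ independent of $p$. The proposition follows.
\end{proof}

\subsection{Upper bounds for joint densities}

\begin{cor}\label{dens}
Let $q_0,\dots,q_m$ be a $c_0$-chain in $\T$. For each $a\ge1$ choose $a^*<a$ with $|q_a-q_{a^*}|\le2\rho_a$, and set
\[
F=(u(q_0),X_{q_1,q_{1^*}},\dots,X_{q_m,q_{m^*}}).
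\]
For $\Psi\in\mathbb D^\infty$, the measure $E[\Psi;F\in dy]$ has a continuous density $\pi_F^\Psi$. For every $\ell$, there are $n,p,C$, depending on the chain only through $m$ and $c_0$, such that
\[
|E[\Psi e^{i\theta\cdot F}]|\le C\|\Psi\|_{n,p}(1+|\theta|)^{-\ell},\qquad
|\pi_F^\Psi(y)|\le C\|\Psi\|_{n,p}(1+|y|)^{-\ell}.
\]
\end{cor}

\begin{proof}
By Proposition \ref{incr}, all the norms $\|F\|_{n,p}$ are uniformly bounded. By Proposition \ref{det} and a triangular change of variables, so are all moments of the inverse determinant of the Malliavin matrix of $F$. The first estimate now follows from the integration by parts formula \cite[Proposition 2.1.4]{Nu}. For the second, apply the first to $\Psi(1+|F|^2)^\ell$ and use Fourier inversion.
\end{proof}

Take $\Psi=1$ and $m\in\{0,1\}$. By Fourier inversion and dominated convergence, $\pi_q(z)$ is bounded and jointly continuous on $\T\times\R^d$. For $q\ne q'$ in $\T$, the density of $(u(q),u(q'))$ satisfies
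\begin{equation}\label{two}
\pi_{q,q'}(z,z')\le\frac{C_\ell}{|q-q'|^{Hd}}\Big(1+\frac{|z-z'|}{|q-q'|^H}\Big)^{-\ell}\qquad\text{for every }\ell.
\end{equation}

\subsection{Proof of Theorem \ref{lower}}\label{ss-lower}

By inner regularity of measures, we may assume that $A$ is compact. Let $\mu$ be a probability measure on $A$ with $I_\alpha(\mu)<\infty$. For $j\ge0$ set
\[
f=\sum_{B\in\cD_j}\frac{\mu(B)}{|B|}1_B,\qquad Y=\int_\Theta f(u(q))\,dq.
\]
By (F2) and the continuity of $\pi_q(z)$, we have $E[Y]\ge c$. By \eqref{two} and Lemma \ref{energy},
\[
E[Y^2]\le C\cE_0(f)\le C\cE_0(\mu)\le CI_\alpha(\mu).
\]
Hence $P\{Y>0\}\ge c/I_\alpha(\mu)$. On $\{Y>0\}$, the compact sets $u(\Theta)$ and $A$ are within distance $\sqrt d\,2^{-j}$ of each other. Let $j\to\infty$ and optimize over $\mu$.\qed

\section{Conditions on occupation integrals for upper bounds}\label{s-cond}

In this section the equation plays no role, and $u$ may be any continuous $\R^d$-valued random field on $\T\cap\Pi$. Fix a unit vector $e$ parallel to $\Pi$. Given $q_0\in\Theta_{m_*}$, set
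\[
r_i=2^{-i/H},\qquad R_i=\{q\in\Pi:\ |q-q_0-r_ie|\le r_i/4\}.
\]
We consider two conditions.

\begin{description}
\item[(R1)] The densities of the $u(q)$ are uniformly bounded, and \eqref{two} holds.
\item[(R2)] For all $n\ge1$ and $C_0\ge1$, there are positive constants $c_1,\kappa,L_0,C$ with the following property. Let $q_0\in\Theta_{m_*}$, $L\ge L_0$ and $0<\ep\le W$. Let $\cI_1,\dots,\cI_n$ be disjoint finite sets of integers $\ge L$, such that distinct elements of their union $\cI$ differ by at least $L$. Let $\chi$ be a probability density on $\R^d$, and let $f_i\ge0$, $i\in\cI$, be bounded functions. Put $w_i=2^{i\alpha}\int f_i$, and suppose that

(i) $|z-z'|\le C_02^{-i}$ whenever $\chi(z)f_i(z')>0$;

(ii) $w_i\le\ep$ and $\cE_i(f_i)\le C_0\,\ep\int f_i$;

(iii) $W_a:=\sum_{i\in\cI_a}w_i\ge W$ for $a=1,\dots,n$.

Then
\[
E\Big[\chi(u(q_0));\ \sum_{i\in\cI}\int_{R_i}f_i(u(q))\,dq\le c_1W\Big]\le C\big((\ep/W)^n+2^{-\kappa L}\big).
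\]
\end{description}

Condition (R2) is a law of large numbers. Given the value of $u(q_0)$, one expects the $i$-th integral to have mean of order $w_i$ and second moment at most of order $\ep w_i$, and the different scales to be almost independent.

\begin{thm}\label{upper}
Under (R1) and (R2), there is $C<\infty$ such that for every Borel set $A\subset\mathcal O$,
\[
P\{u(\Theta)\cap A\ne\emptyset\}\le C\Capa_\alpha(A).
\]
\end{thm}

The statement is trivial when $\alpha<0$, so we assume $\alpha\ge0$. The hitting probability of a random compact set is a Choquet capacity. By the capacitability theorem, we may therefore assume that $A$ is compact and non-empty.

\subsection{The equilibrium measure and its occupation integrals}

Fix an integer $J\ge1$. Call \emph{leaves} the cubes of $\cD_J$ within distance $2^{-J}$ of $A$. Their union $A_J$ is a neighbourhood of $A$. Let $\mathcal T$ be the tree formed by the leaves and their ancestors in $\cD_0,\dots,\cD_{J-1}$. For a measure $\mu$ on $A_J$ with constant density on each leaf, and for $B\in\mathcal T\cap\cD_j$, set
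\[
w(B)=2^{j\alpha}\mu(B),\qquad V(B)=\sum_{B'\in\mathcal T,\ B'\supseteq B}w(B').
\]
Choose $\mu\ge0$ to minimize $\sum_{B\in\mathcal T}w(B)\mu(B)-2\|\mu\|$. Differentiating in the mass of a leaf shows that $V\ge1$ on all leaves, with equality on those of positive mass.

In fact every leaf has positive mass. Otherwise, its value of $V$ would be either $0$ or that of its smallest ancestor of positive mass. The latter is strictly less than the value $1$ taken at a leaf of positive mass below that ancestor.

Thus $V=1$ on all leaves, and
\begin{equation}\label{mass}
\sum_{B\in\mathcal T}w(B)\mu(B)=\|\mu\|.
\end{equation}
By Lemma \ref{energy}(b) and (c), $I_\alpha(\mu)\le C\|\mu\|$. Consequently
\begin{equation}\label{masscap}
\|\mu\|\le C\Capa_\alpha(A_J).
\end{equation}
To each $B\in\mathcal T$ attach the interval $I(B)=\,]V(B)-w(B),V(B)]$. Along each branch of $\mathcal T$, these intervals partition $]0,1]$.

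For $B\in\cD_j$, let $B^{(m)}$ be the set of points within distance $2^{-m-j}$ of $B$. For $m\ge m_*$, define
\[
g_m=\sum_{B\in\mathcal T:\ V(B)>1-2^{-m}}\frac{w(B)\mu(B)}{|B|}\,1_{B^{(m)}},\qquad Z_m=\int_{\Theta_m}g_m(u(q))\,dq,
\]
and set $\delta_m=2^{-(7+2Q)m}$. By (R1) and \eqref{mass},
\begin{equation}\label{mean}
E[Z_m]\le C\|\mu\|.
\end{equation}

Fix an integer $n>7+2Q$. The main estimate is the following.

\begin{prop}\label{spine}
There are $m_0\ge m_*$ and $C$, independent of $A$ and $J$, with the following property. Let $m\ge m_0$ and $q_0\in\Theta_{m+1}$. Let $B_*\in\mathcal T$ satisfy $V(B_*)>1-2^{-m-1}$, and let $\chi$ be the uniform probability density on $B_*^{(m+1)}$. Then
\[
E[\chi(u(q_0));\,Z_m<\delta_m]\le C2^{-nm}.
\]
\end{prop}

\begin{proof}
Put $\tau=2^{-m}$ and $\ep=\tau^3$; throughout, $m$ is large. Let $B_i\in\cD_i$ be the cubes that contain $B_*$, including $B_*$ itself, and write $w_i=w(B_i)$. Let $\cI^0$ be the set of $i$ with $V(B_i)>1-\tau$. Then $\sum_{i\in\cI^0}w_i>\tau/2$.

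\medskip
\noindent{\bf Case 1: $w_i>\ep$ for some $i\in\cI^0$.}
Let $R=\{q\in\Pi:|q-q_0|^H\le\tau^22^{-i}\}$, which is a subset of $\Theta_m$. Suppose that $\chi(u(q_0))>0$, $q\in R$ and $|X_{q,q_0}|\le1/(2\tau)$. Then $|u(q)-u(q_0)|\le\tau2^{-i}/2$, so $u(q)\in B_i^{(m)}$ and
\[
g_m(u(q))\ge w_i\,\mu(B_i)\,2^{id}=w_i^2\,2^{iQ}.
\]
If this occurs on at least half of $R$, then
\[
Z_m\ge c\,\ep^22^{iQ}(\tau^22^{-i})^Q=c\,\tau^{6+2Q}\ge\delta_m.
\]
By Markov's inequality on $R$, and then by \eqref{two} with $\ell=n+d$,
\[
E[\chi(u(q_0));Z_m<\delta_m]\le2\sup_{q\in R\setminus\{q_0\}}E\big[\chi(u(q_0));|X_{q,q_0}|>1/(2\tau)\big]\le C\tau^n.
\]

\noindent{\bf Case 2: $w_i\le\ep$ for all $i\in\cI^0$.}
Let $L=2^m$. Remove from $\cI^0$ the indices $i<L$, whose total weight is at most $L\ep=\tau^2$. Remove also those with $V(B_i)>1-\ep$, whose total weight is at most $2\ep$. The remaining indices have weight at least $\tau/4$, so those in some residue class modulo $L$ have weight at least $\tau^2/4$. Call this set of indices $\cI$. Since each weight is at most $\tau^3$, we can split $\cI$ into $\cI_1,\dots,\cI_n$, each of weight at least $W:=\tau^2/(8n)$.

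Let $i\in\cI$ and $V(B_i)<s\le V(B_i)+\ep$. Let $\mathcal S_{i,s}$ be the set of $B\in\mathcal T$ with $B\subset B_i$ and $s\in I(B)$. Because $s\le1$, these cubes are disjoint and carry all the mass of $B_i$. Define
\[
f_{i,s}=\sum_{B\in\mathcal S_{i,s}}\frac{\mu(B)}{|B|}1_B,\qquad f_i=\frac1\ep\int_{V(B_i)}^{V(B_i)+\ep}f_{i,s}\,ds.
\]
The function $f_i$ is supported in $B_i$, and $2^{i\alpha}\int f_i=w_i$. Since $I(B)$ has length $w(B)$, we also have $\ep f_i\le g_m$.

We next bound $\cE_i(f_{i,s})$. The parent of a cube $B\in\mathcal S_{i,s}$ either is $B_i$, or has its interval inside $]V(B_i),s[$. In both cases the parent has weight at most $\ep$, so $w(B)\le2^\alpha\ep$. It follows that
\[
\sum_{B\subseteq B'\subseteq B_i}w(B')\le(2+2^\alpha)\ep.
\]
On each such cube $B'$, the mass of $f_{i,s}$ equals $\mu(B')$. The cubes strictly inside $B$ are handled by Lemma \ref{energy}(c). Therefore
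\[
\cE_i(f_{i,s})\le\sum_{B\in\mathcal S_{i,s}}\mu(B)\Big(\sum_{B\subseteq B'\subseteq B_i}w(B')+Cw(B)\Big)\le C\ep\,\mu(B_i).
\]
By convexity, $f_i$ obeys the same bound. Conditions (i)--(iii) of (R2) thus hold, with $C_0$ depending only on $d$ and $\alpha$.

The sets $R_i$, $i\in\cI$, are disjoint and contained in $\Theta_m$. Hence $Z_m<\delta_m$ implies
\[
\sum_{i\in\cI}\int_{R_i}f_i(u(q))\,dq\le\frac{Z_m}{\ep}<\tau^{4+2Q}\le c_1W.
\]
By (R2), the expectation is at most $C((8n\tau)^n+2^{-\kappa/\tau})\le C\tau^n$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}

Expand $Z_{m+1}$ as a sum over $B_*$ and an integral over $q_0$. Proposition \ref{spine} and \eqref{mass} give, for $m\ge m_0$,
\begin{equation}\label{step}
P\{Z_{m+1}\ge\delta_{m+1},\ Z_m<\delta_m\}\le\frac{E[Z_{m+1};\,Z_m<\delta_m]}{\delta_{m+1}}\le C\|\mu\|\,2^{-(n-7-2Q)m}.
\end{equation}

Every leaf appears in every $g_m$. So on $A_J$, the functions $g_m$ are bounded below by a positive constant that does not depend on $m$. Suppose that $u(\Theta)$ meets $A$. By continuity, $u$ takes values in $A_J$ on a neighbourhood of some point of $\Theta$. Hence $\liminf_m2^{mN}Z_m>0$, and since $N<7+2Q$, we get $Z_m\ge\delta_m$ for all large $m$.

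In that case, either $Z_{m_0}\ge\delta_{m_0}$, or one of the events in \eqref{step} occurs. By \eqref{mean}, \eqref{step} and \eqref{masscap},
\[
P\{u(\Theta)\cap A\ne\emptyset\}\le C\|\mu\|\le C\Capa_\alpha(A_J),
\]
with $C$ independent of $J$. Finally, $\limsup_J\Capa_\alpha(A_J)\le\Capa_\alpha(A)$, by weak compactness of probability measures and lower semicontinuity of $I_\alpha$.\qed

\section{Study of the occupation integrals and upper bounds}\label{s-upper}

We return to the solution of \eqref{spde}, for which (R1) was proved in Section \ref{s-lower}. Let $e$ be the unit vector parallel to $\Pi$ along which time increases fastest. If time is constant on $\Pi$, any unit vector parallel to $\Pi$ will do.

\begin{thm}\label{lln}
With this choice of $e$, the solution of \eqref{spde} satisfies (R2).
\end{thm}

\subsection{Conditionally Gaussian increments}

Let $\cR$ be the Fourier multiplier $c|\xi|^{(\beta-k)/2}$, normalized to be an isometry from $\cH$ to $L^2(\R^k)$. For $0<\beta'<2\wedge k$, the Hardy-Littlewood rearrangement inequality gives
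\begin{equation}\label{HL}
\sup_{\eta}\int\min(r,|\xi-\eta|^{-1})^2|\xi|^{\beta'-k}d\xi\le Cr^{2-\beta'}.
\end{equation}
For distinct $q,q'\in\T$ with $|q-q'|\le t_*$, we have $c\le\|K_{q,q'}\|_{\cH_T}\le C$. The upper bound comes from \eqref{Ghat} and \eqref{HL}, and the lower bound from Lemma \ref{lnd} with $\ep=t_*$. Define the random matrix
\[
\Sigma_{q,q'}=\int_0^Tds\int dy\,\big(\cR K_{q,q'}(s,y)\big)^2\,(\sigma\sigma^{\sf T})(u(s,y)).
\]
By (P1) and (P2), its eigenvalues lie in a fixed interval $[c,C]$. By (F1), all its norms $\|\cdot\|_{m,p}$ are bounded uniformly in $q$ and $q'$.

\begin{lem}\label{mixed}
There is $\kappa>0$ such that the following holds for all large $\Lambda$. Let $q_0\in\T$, and let $(q_a,q_a')$, $1\le a\le m$, be pairs of distinct points of $\T$. Write $\rho_a=|q_a-q_a'|$, $X_a=X_{q_a,q_a'}$ and $\Sigma_a=\Sigma_{q_a,q_a'}$. Assume that $\rho_a\le1/\Lambda$ for all $a$, and that $\rho_a/\rho_1\notin\,]1/\Lambda,\Lambda[$ for $a\ge2$. Set
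\[
Y=(u(q_0),X_2,\dots,X_m,\Sigma_1,\dots,\Sigma_m).
\]
Then, for $\theta\in\R^d$ and every bounded Lipschitz function $h$,
\[
\Big|E\Big[h(Y)\big(e^{i\theta\cdot X_1}-e^{-\theta^{\sf T}\Sigma_1\theta/2}\big)\Big]\Big|\le C_m\Lambda^{-\kappa}(1+|\theta|)^2\big(\|h\|_\infty+{\rm Lip}(h)\big).
\]
\end{lem}

\begin{proof}
Spatial translations of the noise induce a strongly continuous unitary group on $L^2(\Omega)$. A field $Z$ on $\R^k$ that is covariant under this group has a spectral representation $Z(y)=\int e^{i\eta\cdot y}\mathcal Z(d\eta)$, with a spectral measure $\nu$ of total mass $\|Z(0)\|_2^2$. For a finite signed measure $K$,
\begin{equation}\label{spec}
E|\widehat{ZK}(\xi)|^2=\int|\hat K(\xi-\eta)|^2\,\nu(d\eta).
\end{equation}
All the fields below are covariant. Combining \eqref{spec}, \eqref{Ghat} and \eqref{HL} gives
\begin{equation}\label{L2}
E\|ZK_{q,q'}(s)\|_\cH^2\le C\|Z(0)\|_2^2.
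\end{equation}
Put $\lambda=\Lambda^{1/4}\ge3$ and $K_a=K_{q_a,q_a'}$.

\medskip
\noindent{\it Step 1: low frequencies.}
Let $P_\lambda$ be the orthogonal projection of $\cH$ on the frequencies $|\xi|\le\lambda$. Let $\cL$ be the $\sigma$-field generated by the corresponding part of the noise. Let $v$ solve \eqref{mild} with $P_\lambda$ applied to the stochastic integrand. Since $P_\lambda$ is a contraction, Picard iteration constructs $v$, and shows that it is adapted, covariant and $\cL$-measurable.

Choose $\beta'\in\,]\beta,2\wedge k[$. On $\{|\xi|>\lambda\}$ we have $|\xi|^{\beta-k}\le\lambda^{\beta-\beta'}|\xi|^{\beta'-k}$. So \eqref{spec} and \eqref{HL} give
\[
E\|(1-P_\lambda)(G_q(s)\sigma(u(s)))\|_\cH^2\le C\lambda^{\beta-\beta'}.
\]
By \eqref{pos} and Gronwall's lemma, $\|u(q)-v(q)\|_2\le C\lambda^{-\kappa}$ uniformly on $[0,T]\times\R^k$.

Set $\bar\sigma(s,\cdot)=\phi_\lambda*\sigma(v(s,\cdot))$. This field is bounded, adapted and $\cL$-measurable, and its spatial spectrum lies in $\{|\eta|\le2\lambda\}$. Using Proposition \ref{incr}, we obtain
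\begin{equation}\label{sbar}
\sup_{s,y}\|\sigma(u(s,y))-\bar\sigma(s,y)\|_2\le C\lambda^{-\kappa}.
\end{equation}

\noindent{\it Step 2: approximation of $X_a$.}
Let
\[
\bar K_a=(\phi_{\lambda/\rho_a}-\phi_{1/(\lambda\rho_a)})*K_a,\qquad \bar X_a=\iint\bar K_a\,\bar\sigma\,dM.
\]
The Fourier transform of $K_a-\bar K_a$ is dominated by that of $K_a$, and it vanishes for $2/\lambda\le\rho_a|\xi|\le\lambda$. By \eqref{Ghat}, uniformly in $s$ and in $|\eta|\le2\lambda$,
\begin{multline}\label{band}
\int|\widehat{(K_a-\bar K_a)}(s,\xi)|^2|\xi+\eta|^{\beta-k}d\xi\le C\rho_a^{\beta}\int_{|\xi|\le2/(\lambda\rho_a)}|\xi|^{\beta-k}d\xi\\
+C\rho_a^{-2H}\int_{|\xi|\ge\lambda/\rho_a}|\xi|^{\beta-k-2}d\xi\le C(\lambda^{-\beta}+\lambda^{-2H}).
\end{multline}

By \eqref{spec} at $\xi=0$ and \eqref{Ghat}, the drift part of $X_a$ has $L^2$ norm at most $C\rho_a^{1-H}$. In the stochastic integral, first replace $\sigma(u)$ by $\bar\sigma$, using \eqref{L2} and \eqref{sbar}. Then replace $K_a$ by $\bar K_a$, using \eqref{spec} and \eqref{band}. This gives
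\[
\|X_a-\bar X_a\|_2\le C\lambda^{-\kappa}.
\]

Since $1/(\lambda\rho_a)\ge\lambda^3$, the spectrum of $\bar K_a\bar\sigma$ lies in the annulus
\[
\{1/(2\lambda)\le\rho_a|\xi|\le3\lambda\}.
\]
These annuli do not meet $\{|\xi|\le\lambda\}$. The first is disjoint from all the others, because $\Lambda>6\lambda^2$. Thus the $\bar X_a$ are integrals of $\cL$-measurable integrands against a part of the noise that is independent of $\cL$. Given $\cL$, they are centered and jointly Gaussian, and $\bar X_1$ is independent of $(\bar X_a)_{a\ge2}$. The conditional covariance of $\bar X_a$ is
\[
\bar\Sigma_a=\iint\cR(\bar K_a\bar\sigma)\,\cR(\bar K_a\bar\sigma)^{\sf T}\,ds\,dy.
\]

\noindent{\it Step 3: approximation of $\Sigma_a$.}
Write
\[
\cR(\bar K_a\bar\sigma)-\sigma(u)\cR K_a=\big[\cR(\bar K_a\bar\sigma)-\bar\sigma\cR\bar K_a\big]+\bar\sigma\,\cR(\bar K_a-K_a)+(\bar\sigma-\sigma(u))\,\cR K_a.
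\]
In $L^2(\Omega\times[0,T]\times\R^k)$, the last two terms have norm at most $C\lambda^{-\kappa}$, by \eqref{band} with $\eta=0$ and by \eqref{sbar}. Let $\nu_s$ be the spectral measure of $\bar\sigma(s)$. The squared norm of the first term is
\[
c\int_0^Tds\int\nu_s(d\eta)\int|\hat{\bar K}_a(s,\xi)|^2\big(|\xi+\eta|^{\frac{\beta-k}2}-|\xi|^{\frac{\beta-k}2}\big)^2d\xi\le C\lambda^{-4},
\]
since $|\eta|\le2\lambda$ and $|\xi|\ge\lambda^3$ on the domain of integration. By the Cauchy-Schwarz inequality, $\|\Sigma_a-\bar\Sigma_a\|_1\le C\lambda^{-\kappa}$.

Now let $\bar Y=(v(q_0),\bar X_2,\dots,\bar X_m,\bar\Sigma_1,\dots,\bar\Sigma_m)$. Conditioning on $\cL$ shows that
\[
E\Big[h(\bar Y)\big(e^{i\theta\cdot\bar X_1}-e^{-\theta^{\sf T}\bar\Sigma_1\theta/2}\big)\Big]=0.
\]
The approximations of Steps 1--3 finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{lln}}

Let $\varphi_\Sigma$ be the centered Gaussian density with covariance $\Sigma$. For $i\in\cI$ and $q\in R_i$, define
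\[
\bar f_i(q)=\int f_i\big(u(q_0)+|q-q_0|^Hy\big)\,\varphi_{\Sigma_{q,q_0}}(y)\,dy,
\]
and set
\[
S_a=\sum_{i\in\cI_a}\int_{R_i}\big(f_i(u(q))-\bar f_i(q)\big)\,dq.
\]
On $R_i$, $|q-q_0|^H$ is comparable to $2^{-i}$, and the volume of $R_i$ is $c2^{-iQ}$. The eigenvalues of $\Sigma_{q,q_0}$ lie in $[c,C]$. So by (i), there is $c_1>0$ such that
\[
\int_{R_i}\bar f_i(q)\,dq\ge2c_1w_i\qquad\text{whenever }\chi(u(q_0))>0.
\]
On the event in (R2), we then have $S_a\le-c_1W_a$ for every $a$. It therefore suffices to prove that
\begin{equation}\label{goal}
E\Big[\chi(u(q_0))\prod_{a=1}^nS_a^2\Big]\le C\big((\ep/W)^n+2^{-\kappa L}\big)\prod_{a=1}^nW_a^2.
\end{equation}

The left side is a sum over $i_1,\dots,i_{2n}$, with $i_{2a-1},i_{2a}\in\cI_a$, of integrals over $q_j\in R_{i_j}$ of
\[
\mathcal M=E\Big[\chi(u(q_0))\prod_{j=1}^{2n}\big(f_{i_j}(u(q_j))-\bar f_{i_j}(q_j)\big)\Big].
\]
We may assume that the $q_j$ are distinct. Let $\mathcal P=\{a:i_{2a-1}=i_{2a}\}$, and for $a\in\mathcal P$ put $s_a=|q_{2a}-q_{2a-1}|$. We call $j$ \emph{single} if it does not belong to one of these pairs. Each $R_i$ contains at most two of the points.

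\medskip
\noindent{\it Step 1: the points form a chain.}
Take $q_0$ together with any subset of $\{q_1,\dots,q_{2n}\}$, and order these points by $e\cdot q$. By the choice of $e$, they are then ordered by time. We claim that they form a $c_0$-chain, with $c_0$ depending only on $n$ and $k$.

Suppose that $q\in R_i$, and that $q'=q_0$ or $q'\in R_{i'}$ with $i'>i$. For large $L$,
\begin{equation}\label{cone}
q-q'=r_i(e+e'),\qquad|e'|\le1/3.
\end{equation}
Consider a step of the sequence, of length $\rho$, that ends in $R_i$. Then $\rho\le4r_i/3$. Apart from the step itself, every difference in \eqref{chain} has the form \eqref{cone}, with $i$ replaced by some $i''\le i$. So all these differences have length at least $\rho/2$.

Let $k\ge2$. For a unit vector $e''\in\R^{1+k}$, the function $\omega\mapsto\tau_\omega(e'')$ vanishes only on a null set. By compactness, the measure of $\{\omega:|\tau_\omega(e'')|\le c\}$ tends to $0$ with $c$, uniformly in $e''$. The claim follows by a union bound.

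Let $k=1$. Since $\tau_1(q)^2+\tau_{-1}(q)^2=2|q|^2$, we can choose $\omega\in\{-1,1\}$ with $|\tau_\omega|\ge\rho$ on the given step. If $N=1$, all differences are collinear, so this $\omega$ works for all of them. If $N=2$, then $e=(1,0)$, and $|\tau_\omega(e+e')|\ge1/2$ for both values of $\omega$. This proves the claim.

\medskip
\noindent{\it Step 2: a bound for $\mathcal M$.}
Expand the product in $\mathcal M$. For a given term, let $\cJ$ be the set of $j$ for which the factor $f_{i_j}(u(q_j))$ is chosen. If $j\in\cJ$ and $q_j$ is the second of two points indexed by $\cJ$ in the same $R_i$, let $j^*$ be the index of the first. In all other cases let $j^*=0$. Put
\[
y_0=z_0,\qquad y_j=\frac{z_j-z_{j^*}}{|q_j-q_{j^*}|^H},
\]
\[
F=\big(u(q_0),(X_{q_j,q_{j^*}})_{j\in\cJ}\big),\qquad\Psi=\prod_{j\notin\cJ}\varphi_{\Sigma_{q_j,q_0}}(y_j).
\]
By Fubini's theorem and a change of variables, the term equals
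\begin{equation}\label{term}
(-1)^{|\cJ|}\int\chi(z_0)\prod_{j=1}^{2n}\frac{f_{i_j}(z_j)}{|q_j-q_{j^*}|^{Hd}}\ \pi_F^\Psi\big(y_0,(y_j)_{j\in\cJ}\big)\,dz_0\cdots dz_{2n}.
\end{equation}
All the norms $\|\Psi\|_{m,p}$ are bounded uniformly in the $y_j$. By Step 1 and \eqref{cone}, Corollary \ref{dens} applies to $F$. Hence $|\mathcal M|\le C\mathcal B$, where
\[
\mathcal B=\prod_{j\ {\rm single}}\Big(2^{i_jd}\int f_{i_j}\Big)\prod_{a\in\mathcal P}\mathcal B_a
\]
and, with $i=i_{2a}$,
\[
\mathcal B_a=2^{id}\iint f_i(z)f_i(z')\Big[2^{id}+s_a^{-Hd}\big(1+s_a^{-H}|z-z'|\big)^{-d-1}\Big]dz\,dz'.
\]

\noindent{\it Step 3: cancellation.}
Say that a single $j$ is \emph{isolated} if $s_a/r_{i_j}\notin[2^{-L/3},2^{L/3}]$ for all $a\in\mathcal P$. We claim that
\begin{equation}\label{cancel}
|\mathcal M|\le C2^{-\kappa L}\mathcal B\qquad\text{if some $j$ is isolated.}
\end{equation}

Fix such a $j$, and write $X=X_{q_j,q_0}$ and $\Sigma=\Sigma_{q_j,q_0}$. Group the terms \eqref{term} in pairs whose sets $\cJ$ differ only by $j$. The two terms of a pair have opposite signs and the same factors, except for the density. The difference of the two densities is
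\[
\Delta(y',y_j)=\pi_{(F',X)}^{\Psi}(y',y_j)-\pi_{F'}^{\Psi\varphi_\Sigma(y_j)}(y').
\]
Here $F'$ and $\Psi$ collect the components and the factors that do not involve $j$, and the variables occurring in $\Psi$ are held fixed. The Fourier transform of $\Delta$ is
\[
\hat\Delta(\theta',\theta)=E\Big[\Psi e^{i\theta'\cdot F'}\big(e^{i\theta\cdot X}-e^{-\theta^{\sf T}\Sigma\theta/2}\big)\Big].
\]

Since $\Sigma\ge c\,{\rm Id}$, the Malliavin-Sobolev norms of $e^{-\theta^{\sf T}\Sigma\theta/2}$ decay faster than any power of $|\theta|$. Corollary \ref{dens} therefore gives
\[
|\hat\Delta|\le C_\ell(1+|\theta'|+|\theta|)^{-\ell}\qquad\text{for every }\ell.
\]
The pairs of points that enter $F'$ and $\Psi$ have lengths $|q_l-q_0|$ with $l\ne j$, or $s_a$ with $a\in\mathcal P$. For large $L$, all of these differ from $|q_j-q_0|$ by a factor of at least $2^{L/4}$. Also, $\Psi$ is a bounded Lipschitz function of the matrices $\Sigma_{q_l,q_0}$, uniformly in the $y_l$, on the set where these matrices take their values. We extend it to a bounded Lipschitz function of arbitrary matrices. Lemma \ref{mixed} with $\Lambda=2^{L/4}$ then gives
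\[
|\hat\Delta|\le C2^{-\kappa L}(1+|\theta'|+|\theta|)^3.
\]
Taking the geometric mean of these two bounds and inverting the Fourier transform, we get $|\Delta|\le C2^{-\kappa L}$, with a smaller $\kappa$. Corollary \ref{dens} also gives $|\Delta|\le C_\ell(1+|y'|)^{-\ell}$. A second geometric mean yields
\[
|\Delta|\le C2^{-\kappa L}(1+|y'|)^{-n(d+1)}.
\]
Inserting this in \eqref{term} proves \eqref{cancel}.

\medskip
\noindent{\it Step 4: summation.}
Integrated over $q_j\in R_{i_j}$, the factor of $\mathcal B$ belonging to a single $j$ is at most $Cw_{i_j}$. For $a\in\mathcal P$ and $i=i_{2a}$, Lemma \ref{energy}(a) and (ii) give
\[
\int_{R_i}\int_{R_i}\mathcal B_a\,dq_{2a-1}\,dq_{2a}\le C2^{i\alpha}\Big(w_i\int f_i+\cE_i(f_i)\Big)\le C\ep w_i.
\]
By \eqref{cancel}, and since $\ep\le W_a$, the configurations with an isolated index contribute at most
\[
C2^{-\kappa L}\prod_{a=1}^n(W_a^2+\ep W_a)\le C2^{-\kappa L}\prod_{a=1}^nW_a^2.
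\]

For the other configurations, fix $\mathcal P$ together with the indices and points of its pairs. Distinct $r_i$, $i\in\cI$, differ by a factor of at least $2^L$. So each $s_a$ is within a factor $2^{L/3}$ of at most one of them. For a single $j$ that is not isolated, $i_j$ can therefore take at most $n$ values, of total weight at most $n\ep$. These configurations contribute at most
\[
C\sum_{\mathcal P}(n\ep)^{2(n-|\mathcal P|)}\prod_{a\in\mathcal P}\ep W_a\le C(\ep/W)^n\prod_{a=1}^nW_a^2.
\]
This proves \eqref{goal}, and hence Theorem \ref{lln}.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} The lower bound is Theorem \ref{lower}. Condition (R1) follows from Corollary \ref{dens}, and (R2) is Theorem \ref{lln}. The upper bound is then given by Theorem \ref{upper}.\qed

\section{Appendix}\label{s-app}

The proofs in this section do not depend on Sections \ref{s-lower}--\ref{s-upper}. The first uses a frequency splitting in the manner of Bony's paraproduct \cite{Bony}.

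\begin{lem}\label{product}
Let $p\ge2$, and let $Z$ be a measurable $\mathbb E$-valued random field on $\R^k$ that is bounded in $L^p(\Omega)$. Suppose that $t,t'\in[0,\ep]$ and $|(t,x)-(t',x')|\le r\le\ep$. Put $K=G(t,x-\cdot)-G(t',x'-\cdot)$. Then
\[
\big\|\,\|ZK\|_{\cH\otimes\mathbb E}\big\|_p+\ep^{H-1}\Big\|\int Z\,dK\Big\|_p\le Cr^H\big(\|Z(x)\|_p+\ep^H[Z]_{r,p}\big),
\]
where $C$ depends only on $k$ and $\beta$.
\end{lem}

\begin{proof}
By translation and scaling, we may take $x=0$ and $\ep=1$. Then $K$ is supported in $\{|y|\le2\}$. Let $\chi_0$ be a smooth function equal to $1$ on this ball and supported in $\{|y|<3\}$. By duality,
\[
\Big|\int Z\,dK\Big|\le C\|ZK\|_{\cH\otimes\mathbb E}\Big(\int|\hat\chi_0(\xi)|^2|\xi|^{k-\beta}d\xi\Big)^{1/2},
\]
so only the first term needs to be estimated. After replacing $Z$ by $\chi_0Z$ and normalizing, we may assume that $\sup_y\|Z(y)\|_p\le1$ and $[Z]_{r,p}\le1$.

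For every $\lambda>0$ we have $\|Z(y)-\phi_\lambda*Z(y)\|_p\le C(r+1/\lambda)^H$. Let $Z^*=\phi_{1/r}*Z$. By \eqref{pos}, $(Z-Z^*)K$ contributes at most $Cr^H$. Moreover,
\begin{equation}\label{Zstar}
\sup_y\|Z^*(y)-\phi_\lambda*Z^*(y)\|_p\le C\lambda^{-H}\qquad\text{for all }\lambda>0,
\end{equation}
because the left side vanishes when $\lambda\ge2/r$.

Write $K=\sum K_\lambda$, the sum being over $\lambda=1,2,4,\dots$, where $K_\lambda=\psi_\lambda*K$, $\psi_1=\phi$, and $\psi_\lambda=\phi_\lambda-\phi_{\lambda/2}$ for $\lambda\ge2$. We claim that
\begin{equation}\label{Klam}
\|K_\lambda\|_{L^2}\le C\lambda^{\frac k2-1}\min(1,r\lambda),\qquad\big\|\,|K_\lambda|\,\big\|_\cH\le C\min(1,r\lambda).
\end{equation}
The first bound follows from \eqref{Ghat}. In the second, the bound by a constant follows from $|K_\lambda|\le|\psi_\lambda|*|K|$. To obtain the factor $r\lambda$, write
\[
\big(\psi_\lambda*G(t,x-\cdot)\big)(y)=t\int\psi_\lambda(y-x+ty')\,G(1,dy').
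\]
The gradient of this expression in $(t,x)$ is bounded by a constant times
\[
\int|\psi_\lambda|(y-x+ty')\,G(1,dy')+\big(|\nabla\psi_\lambda|*G(t,x-\cdot)\big)(y).
\]
The $\cH$-norm of this function of $y$ is at most
\[
\big\|\,|\psi_\lambda|\,\big\|_\cH+\|\nabla\psi_\lambda\|_{L^1}\|G(t)\|_\cH\le C\lambda^{\beta/2}+C\lambda\le C\lambda.
\]
Integrating along the segment from $(t,x)$ to $(t',x')$ completes the proof of \eqref{Klam}.

By \eqref{pos}, $Z^*K_1$ contributes at most $Cr$. For $\lambda\ge2$, split
\[
Z^*K_\lambda=(Z^*-\phi_{\lambda/8}*Z^*)K_\lambda+(\phi_{\lambda/8}*Z^*)K_\lambda.
\]
By \eqref{pos}, \eqref{Zstar} and \eqref{Klam}, the first term contributes at most $C\lambda^{-H}\min(1,r\lambda)$. The second has its spectrum in $\{|\xi|\ge\lambda/4\}$, so its $\cH$-norm is at most $C\lambda^{(\beta-k)/2}$ times its $L^2$-norm. By Minkowski's inequality and \eqref{Klam}, it obeys the same bound. Finally, since $0<H<1$,
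\[
\sum_\lambda\lambda^{-H}\min(1,r\lambda)\le Cr^H.\qedhere
\]
\end{proof}

The next lemma uses the decomposition into plane waves that underlies the local nondeterminism of the linear equation in \cite{LX19}.

\begin{lem}\label{lnd}
Let $q_0,\dots,q_m$ be a $c_0$-chain, and let $0<\ep\le t_0$. Call $a$ short if $a\ge1$ and $\rho_a\le\ep$. Put $K_a=K_{q_a,q_{a-1}}$ if $a$ is short, and $K_a=\ep^{-H}G_{q_a}$ otherwise. There is $c=c(m,c_0,k,\beta)>0$ such that for all real $\theta_0,\dots,\theta_m$,
\[
\int_{t_0-\ep}^{t_0}\Big\|\sum_a\theta_aK_a(s)\Big\|_\cH^2ds\ge c\,\ep\sum_a\theta_a^2.
\]
\end{lem}

\begin{proof}
By scaling, take $\ep=1$. Let $\mathcal Q$ denote the left side, and write $\sum\theta_aK_a=\sum\vartheta_aG_{q_a}$. For $s\le t_0$, the Fourier transform of this sum is
\[
\frac{e^{-is|\xi|}A_+(\xi)-e^{is|\xi|}A_-(\xi)}{2i|\xi|},\qquad A_\pm(\xi)=\sum_a\vartheta_ae^{\pm it_a|\xi|-ix_a\cdot\xi}.
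\]
The squared modulus of the numerator, integrated over a time interval of length one, is at least
\[
\Big(1-\frac{|\sin|\xi||}{|\xi|}\Big)\big(|A_+|^2+|A_-|^2\big)\ge\frac{c|\xi|^2}{1+|\xi|^2}\,|A_+|^2.
\]
In polar coordinates, and because the $\vartheta_a$ are real, this gives
\[
\mathcal Q\ge c\int_{S^{k-1}}\mathcal Q_\omega\,d\omega,\qquad
\mathcal Q_\omega=\int_\R\Big|\sum_a\vartheta_ae^{i\lambda\tau_\omega(q_a)}\Big|^2\frac{|\lambda|^{\beta-1}}{1+\lambda^2}\,d\lambda.
\]

Fix $a$. Let $\rho=\rho_a$ if $a$ is short, and $\rho=1$ otherwise. Take $\omega$ in the set \eqref{chain}; if $a=0$, take any $\omega$. Choose $\chi_0\in C_c^\infty(]-1,1[)$ with $\chi_0(0)=1$, and set
\[
g(\tau)=1-\prod_{j\ge a}\Big(1-\chi_0\Big(\frac{\tau-\tau_\omega(q_j)}{c_0\rho}\Big)\Big).
\]
Then $g(\tau_\omega(q_j))$ equals $1$ for $j\ge a$ and $0$ for $j<a$. Also $\|g\|_{L^1}\le C\rho$ and $\|g''\|_{L^1}\le C/\rho$, so that $|\hat g(\lambda)|\le C\rho/(1+\rho^2\lambda^2)$. Fourier inversion and the Cauchy-Schwarz inequality give
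\[
\Big|\sum_{j\ge a}\vartheta_j\Big|^2\le C\mathcal Q_\omega\int|\hat g(\lambda)|^2|\lambda|^{1-\beta}(1+\lambda^2)\,d\lambda\le C\rho^{-2H}\mathcal Q_\omega.
\]
Integrating over these $\omega$ yields $\rho^{2H}|\sum_{j\ge a}\vartheta_j|^2\le C\mathcal Q$. Now
\[
\sum_{j\ge a}\vartheta_j=\rho_a^{-H}\theta_a1_{\{a\ {\rm short}\}}+\sum_{j\ge a,\ j\ {\rm not\ short}}\theta_j.
\]
By downward induction, $\theta_a^2\le C\mathcal Q$ for every $a$ that is not short. The same bound then follows for the short indices.
\end{proof}

Part (b) of the last lemma is the known comparison of Riesz and dyadic energies \cite{BP,PP}.

\begin{lem}\label{energy}
Let $\mu$ be a finite measure on $\R^d$, and let $C_0<\infty$.

(a) For $i\ge0$ and $q\in\Pi$,
\[
\int_{\{|q'-q|\le C_02^{-i/H}\}}\frac{dq'}{|q-q'|^{Hd}}\iint\Big(1+\frac{|z-z'|}{|q-q'|^H}\Big)^{-d-1}\mu(dz)\mu(dz')\le C\cE_i(\mu).
\]

(b) If $\mu$ is supported in $\{|z|\le C_0\}$, then $c\,\cE_0(\mu)\le I_\alpha(\mu)\le C\cE_0(\mu)$.

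(c) If $\mu$ has constant density on $B\in\cD_j$, then the dyadic cubes strictly contained in $B$ contribute at most $C2^{j\alpha}\mu(B)^2$ to $\cE_j(\mu)$.
\end{lem}

\begin{proof}
The function $(1+|z|)^{-d-1}$ is summable over $\mathbb Z^d$. Young's inequality therefore gives
\begin{equation}\label{young}
\iint(1+2^j|z-z'|)^{-d-1}\mu(dz)\mu(dz')\le C\sum_{B\in\cD_j}\mu(B)^2.
\end{equation}
For (a), split the $q'$-integral into shells on which $|q-q'|^H$ is comparable to $2^{-j}$, $j\ge i$. Such a shell has volume at most $C2^{-jQ}$, and \eqref{young} applies.

For (b), note that for $r\le2C_0$,
\[
c\sum_{j\ge0}2^{j\alpha}1_{\{r\le\sqrt d\,2^{-j}\}}\le\mathcal K_\alpha(r)\le C\sum_{j\ge0}2^{j\alpha}(1+2^jr)^{-d-1}.
\]
Take $r=|z-z'|$, integrate, and use \eqref{young} for the upper bound.

For (c), the subcubes in $\cD_{j+l}$ contribute $2^{l(\alpha-d)}2^{j\alpha}\mu(B)^2$, and $\alpha<d$.
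\end{proof}

\end{document}
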